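\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\e}{\mathrm{e}}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\begin{center}
{\Large\bf Quasi-stationary distributions and their domains of attraction for random walks in convex cones}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For a random walk on $\bZ^d$ killed on leaving a convex cone, we determine all quasi-stationary distributions and characterize the domain of attraction of each. The dimension is arbitrary and the cone need not be smooth. The extreme quasi-stationary distributions are indexed by velocities, and the limit is selected by the conditional law of the starting point divided by time. The proof rests on a Liouville theorem for walks whose drift may lie anywhere on the boundary of the cone. This theorem also yields the Martin boundary of the killed walk.
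\end{abstract}

\section{Introduction}

Let $X=(X_t)_{t\ge0}$ be a continuous-time random walk on $\bZ^d$ which jumps by $w\ne0$ at rate $q(w)$. Let $C\subsetneq\bR^d$ be a closed convex cone with non-empty interior and put $E=C\cap\bZ^d$. We write $T$ for the exit time from $E$ and $p_t(x,y)=\bP_x[X_t=y,\ T>t]$. Our standing assumptions are the following:
\begin{itemize}
\item[(A1)] $\kappa(\theta):=\sum_w q(w)(\e^{\theta\cdot w}-1)$ is finite for every $\theta\in\bR^d$.
\item[(A2)] The killed walk is irreducible, that is, $p_t(x,y)>0$ for $x,y\in E$ and $t>0$.
\end{itemize}
Denote by $\cP(A)$ the set of probability measures on $A$. For $\mu\in\cP(E)$ set
\begin{align}
\mu_t(y):=\bP_\mu[X_t=y\mid T>t].
\end{align}
A law $\nu\in\cP(E)$ is a {\it quasi-stationary distribution} if it is left fixed by this evolution. Then $\bP_\nu[T>t]=\e^{-\lambda t}$ for some $\lambda$, called its {\it rate}. Its {\it domain of attraction} is the set of $\mu$ with $\mu_t\to\nu$ as $t\to\infty$. On $E$, pointwise convergence to a probability measure is the same as convergence in total variation, and every such limit of $\mu_t$ is quasi-stationary.

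Following Pakes \cite{Pakes}, a complete treatment of a process should find all quasi-stationary distributions and all their domains of attraction. For one-dimensional diffusions, Yamato \cite{Yamato} reduced the second problem to the tail of the lifetime, provided that an exponential lifetime determines the initial law. This {\it first hitting uniqueness} breaks down in higher dimensions. For a walk with independent coordinates in the quadrant, all products of one-dimensional quasi-stationary distributions whose rates add up to $\lambda$ have the same lifetime. We solve both problems for the walk $X$ in every dimension. The part of the lifetime is taken over by the law
\begin{align}
\pi_t:=\bP_\mu[X_0/t\in\cdot\mid T>t]\in\cP(C),
\end{align}
which describes the velocity at which the surviving paths come in from infinity.

The map $\nabla\kappa$ is a homeomorphism of $\bR^d$ (see Section \ref{sec:pre}). For $v\in\bR^d$ define $\theta(v)$ and $\lambda(v)$ by
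\begin{align}
\nabla\kappa(\theta(v))=-v,\qquad \lambda(v):=-\kappa(\theta(v)),
\end{align}
and put $\lambda_0:=\lambda(0)=-\min\kappa$. Under $\bQ^v_y$, let $Y$ be the walk started at $y$ with rates $q_v(w):=q(-w)\e^{-\theta(v)\cdot w}$. Its drift is $v$, and its exit time from $E$ is again denoted by $T$. We will see in Proposition \ref{prop:ratio} that, for $v\in C$, the limit
\begin{align}
h_v(y):=\lim_{t\to\infty}\frac{\bQ^v_y[T>t]}{\bQ^v_0[T>t]}\qquad(y\in E)\label{eq:hv}
\end{align}
exists, is at least $1$ and grows at most polynomially. Set $g_v(y):=\e^{-\theta(v)\cdot y}h_v(y)$. With $C^*=\{\phi\mid\phi\cdot u\ge0\ (u\in C)\}$, the function $g_v$ is summable exactly when $v$ belongs to
\begin{align}
\cV:=\{v\in C\mid\theta(v)\in\operatorname{int}C^*\}.
\end{align}
Put $\nu_v:=g_v/\sum_y g_v(y)$ for $v\in\cV$ and $\nu_v:=0$ for $v\in C\setminus\cV$. Write $\cV_\lambda:=\{v\in\cV\mid\lambda(v)=\lambda\}$. Our first main result is the following.

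\begin{Thm}\label{thm:main}
Assume {\rm(A1)} and {\rm(A2)}.
\begin{enumerate}
\item The quasi-stationary distributions with rate $\lambda$ are exactly
\begin{align}
\nu_\pi:=\int\nu_v\,\pi(dv)\qquad(\pi\in\cP(\cV_\lambda)),
\end{align}
and $\nu_\pi$ determines $\pi$.
\item For $\mu\in\cP(E)$ and $\pi\in\cP(\cV_\lambda)$, we have $\mu_t\to\nu_\pi$ if and only if $\pi_t\to\pi$ weakly.
\item For every $y\in E$,
\begin{align}
\sup_{\mu\in\cP(E)}\Bigl|\mu_t(y)-\int_C\nu_v(y)\,\pi_t(dv)\Bigr|\xrightarrow[t\to\infty]{}0.
\end{align}
\end{enumerate}
\end{Thm}

For finitely supported $\mu$ we have $\pi_t\to\delta_0$. Hence the Yaglom limit exists if and only if the minimizer $\theta(0)$ of $\kappa$ lies in $\operatorname{int}C^*$, and it is then $\nu_0$. Quasi-stationary distributions can exist when the Yaglom limit does not (Remark \ref{rem:example}).

The second result translates the criterion into conditions on the tail of $\mu$. For a unit vector $u\in C$ and for $x\in C$, set
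\begin{align}
\tau_\mu(u)&:=\liminf_{|z|\to\infty,\ z/|z|\to u}\frac{-\log\mu(z)}{|z|},\\
\ell_\lambda(x)&:=\min\{\phi\cdot x\mid\phi\in C^*,\ \kappa(\phi)\le-\lambda\}.
\end{align}

\begin{Thm}\label{thm:tail}
Let $v\in\cV$, $\lambda=\lambda(v)$ and $\mu\in\cP(E)$. Consider the conditions
\begin{itemize}
\item[\rm(T1)] $\tau_\mu(u)\ge\ell_\lambda(u)$ for every unit vector $u\in C$;
\item[\rm(T2)] there are $x_t\in E$ with $x_t/t\to v$ and $t^{-1}\log\mu(x_t)\to-\theta(v)\cdot v$.
\end{itemize}
Then the following hold:
\begin{enumerate}
\item If $\mu_t\to\nu_v$, then {\rm(T1)} and {\rm(T2)} are satisfied.
\item If $v\ne0$, if {\rm(T1)} and {\rm(T2)} are satisfied, and if the inequality in {\rm(T1)} is strict for $u\ne v/|v|$, then $\mu_t\to\nu_v$.
\item If $v=0$, then $\mu_t\to\nu_0$ if and only if $\tau_\mu(u)\ge\theta(0)\cdot u$ for every unit vector $u\in C$.
\end{enumerate}
In particular, $\mu_t\to\nu_v$ whenever $\log\mu(x)=-\theta(v)\cdot x+o(|x|)$.
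\end{Thm}

The strictness in (ii) cannot be omitted (Remark \ref{rem:strict}). When (T1) is an equality in several directions, the exponential rates no longer decide the limit, and one has to return to Theorem \ref{thm:main} (ii).

Both theorems come from the next one, which identifies the Martin boundary in space and time. Put $C_\lambda:=\{v\in C\mid\lambda(v)=\lambda\}$. For $\lambda<\lambda_0$, the set $\{\kappa\le-\lambda\}$ is a smooth strictly convex body, so every ray of $C$ meets $C_\lambda$ exactly once.

\begin{Thm}\label{thm:martin}
Assume {\rm(A1)} and {\rm(A2)}, and let $y\in E$.
\begin{enumerate}
\item If $t_n\to\infty$, $x_n\in E$ and $x_n/t_n\to v$, then
\begin{align}
\frac{p_{t_n}(x_n,y)}{p_{t_n}(x_n,0)}\xrightarrow[n\to\infty]{}g_v(y).
\end{align}
The function $v\mapsto g_v(y)$ is continuous on $C$.
\item Let $\lambda\in\bR$. A function $g:E\to[0,\infty)$ satisfies $\sum_x g(x)p_t(x,\cdot)=\e^{-\lambda t}g$ for all $t>0$ if and only if $g=\int g_v\,\varpi(dv)$ for a finite measure $\varpi$ on $C_\lambda$. The measure $\varpi$ is unique.
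\item Let $\lambda<\lambda_0$, $v\in C_\lambda$ and $G_\lambda(x,y)=\int_0^\infty\e^{\lambda t}p_t(x,y)dt$. If $|x_n|\to\infty$ and $x_n/|x_n|\to v/|v|$, then $G_\lambda(x_n,y)/G_\lambda(x_n,0)\to g_v(y)$.
\end{enumerate}
\end{Thm}

Apply (ii) and (iii) with $\lambda=0$ to the reversed walk. They show that the Martin boundary of a non-centered walk killed outside $C$ is $C\cap S^{d-1}$, and that all its points are minimal. This consequence holds in discrete time as well, because harmonic functions and Martin kernels do not change when the steps are taken at Poisson times.

\subsection*{Previous studies}

Convergence to non-minimal quasi-stationary distributions has been studied mostly in dimension one. Mart\'{\i}nez, Picco and San Mart\'{\i}n \cite{MPS} treated Brownian motion with drift $-a<0$. They showed that an initial density $\rho$ with $\log\rho(x)\sim-(a-\delta)x$, where $0<\delta<a$, is attracted to the law with density proportional to $\e^{-ax}\sinh(\delta x)$. The last assertion of Theorem \ref{thm:tail} is the lattice counterpart of this result in all dimensions. Ornstein--Uhlenbeck processes were treated in \cite{LSM}, Kummer diffusions in \cite{Yamato}, and the nearest-neighbor walk on the half-line in \cite{Pollett}. For drifted Brownian motion, Lee and Ben-Ari \cite{LB} used the explicit transition density to build a measure on velocities whose concentration implies convergence. Our $\pi_t$ is a version of their measure. For general Markov chains, Ben-Ari and Jiang \cite{BJ} represent quasi-stationary distributions through an abstract Martin boundary.

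For walks in cones started at a fixed point, Garbit and Raschel \cite{GR} found the exponential rate of survival. Duraj \cite{Duraj} obtained the Yaglom limit when $\theta(0)\in\operatorname{int}C^*$, using the theory of Denisov and Wachtel \cite{DW}. We are not aware of an earlier description of the domains of attraction of non-minimal quasi-stationary distributions for such walks with $d\ge2$.

The Martin boundary of a non-centered walk was determined by Ney and Spitzer \cite{NS} for $\bZ^d$, by Ignatiouk-Robert and Loree \cite{IL} for the quadrant, and by Ignatiouk-Robert \cite{I3} for convex cones with $C^1$ boundary. For orthants, \cite{I1} reduces the question to uniqueness of the positive harmonic function of centered walks in lower dimensions. Uniqueness for centered walks is proved in \cite{BMS} and \cite{DRTW}. Some of these works need fewer moments than (A1).

The closest approach to ours is that of \cite{I2,I3}, from which we take the idea that limits of Martin kernels are monotone along the cone after tilting. There the limit is identified with a renewal function of ladder heights. That function is harmonic when the tilted walk has infinite mean exit time, which can fail if the drift points along an edge of the cone. Our Theorem \ref{thm:liouville} gives uniqueness for every drift in $C$ by one argument, whatever the shape of $C$ near that direction. Its proof is in the spirit of probabilistic proofs of the boundary Harnack principle \cite{BB}. The comparison inequalities of Lemma \ref{lem:comp} are of the type introduced by Kingman and Orey \cite{KO}.

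\subsection*{Outline of the paper}

Section \ref{sec:pre} collects estimates for the walk $Y$. The Liouville theorem is proved in Section \ref{sec:liouville} and Theorem \ref{thm:martin} in Section \ref{sec:ratio}. Section \ref{sec:qsd} contains the proofs of Theorems \ref{thm:main} and \ref{thm:tail} and two examples.

\section{Preliminary}\label{sec:pre}

The letters $K$ and $c$ denote positive constants which may change from line to line. They may depend on $q$, $C$, $v$ and on parameters fixed beforehand. We use the same symbol for a probability and its expectation.

\subsection{The order defined by the cone}

Write $\xi\succeq\xi'$ if $\xi-\xi'\in C$. Fix $b\in\bZ^d$ such that $C$ contains the closed unit ball centered at $b$. Then
\begin{align}
-rb\preceq\xi\preceq rb\qquad(|\xi|\le r).\label{eq:order}
\end{align}
Rounding $\xi+\sqrt d\,b$ to a nearest lattice point shows that every $\xi\in C$ is within a fixed distance $R_0$ of $E$. In particular $\sum_{y\in E}\e^{-\theta\cdot y}=\infty$ if $\theta\cdot u\le0$ for some $u\in C\setminus\{0\}$, that is, if $\theta\notin\operatorname{int}C^*$.

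Since $E+E\subset E$, a path in $E$ stays in $E$ when it is translated by an element of $E$. Since $E-E=\bZ^d$, assumption (A2) makes the unkilled walk irreducible. Thus $\kappa$ has a positive definite Hessian and grows superlinearly, so $\nabla\kappa$ is a homeomorphism of $\bR^d$.

\subsection{Time reversal and tilting}

Let $p^v_t(y,x)=\bQ^v_y[Y_t=x,\ T>t]$. The total jump rate of $Y$ is $a:=\sum_w q_v(w)=\sum_w q(w)-\lambda(v)$. Comparing the weight of a path of $X$ with the weight of its reversal as a path of $Y$, we obtain
\begin{align}
p_t(x,y)=\e^{-\lambda(v)t+\theta(v)\cdot(x-y)}\,p^v_t(y,x).\label{eq:rev}
\end{align}
Put $Z_t:=Y_t-Y_0-tv$. By (A1) and Chernoff's bound, for fixed $M,\eps>0$,
\begin{align}
\bP_x[\e^{M|X_t-x|}]&\le K\e^{Kt}\qquad(t\ge0),\label{eq:mgf}\\
\bQ^v[|Z_t|\ge r]&\le K\e^{-cr}\qquad(r\ge\eps t).\label{eq:chernoff}
\end{align}

\begin{Lem}\label{lem:lower}
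Let $v\in\bR^d$.
\begin{enumerate}
\item For every $M>0$ there is $K$ such that $p^v_s(y,y')\ge\e^{-Ks}$ for all $y,y'\in E$ with $|y-y'|\le Ms$.
\item If $t_n\to\infty$, $x_n,y_n\in E$ and $(x_n-y_n)/t_n\to v$, then $t_n^{-1}\log p^v_{t_n}(y_n,x_n)\to0$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) For each of the $2d$ signed coordinate vectors, fix a path of the unkilled walk $Y$ with that displacement. Concatenating these, we join $y$ to $y'$ by $O(|y-y'|)$ jumps while staying within a fixed integer distance $R$ of the segment $[y,y']$. After translation by $Rb$, this path lies in $E$ by \eqref{eq:order}. We join $y$ to $y+Rb$, and $y'+Rb$ to $y'$, by translates of fixed paths in $E$ between $0$ and $Rb$. For $y\neq y'$ this gives a path in $E$ with $n\le Ks$ jumps, all taken from a fixed finite set. For $y=y'$ take $n=0$. The walk makes exactly these jumps up to time $s$ with probability at least $\e^{-as}(cs)^n/n!\ge\e^{-K's}$.

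(ii) Drop the index $n$, fix $0<\eps<1/2$ and put $R=\lceil\eps t\rceil$. In time $\eps t$, let the walk move from $y$ to $y+Rb$. Then let it run for time $(1-2\eps)t$. By the law of large numbers, with probability tending to one, at each time $s$ of this stage it is within distance $R$ of $y+Rb+(s/t)(x-y)$, and hence in $C$. It ends within distance $M\eps t$ of $x$, where $M$ does not depend on $\eps$. Let it move to $x$ in the remaining time $\eps t$. By (i), we get $p^v_t(y,x)\ge\frac12\e^{-K\eps t}$ for large $t$, with $K$ independent of $\eps$.
\end{proof}

\subsection{Two comparison inequalities}

From now on we omit the superscript of $\bQ^v$ and write $Q_tf(y)=\bQ_y[f(Y_t);\,T>t]$.

\begin{Lem}\label{lem:comp}
Let $z\in E$ and $s>0$, and let $0<\eps<1$. There are $c,t_0>0$ such that, for all $t\ge t_0$, $y\in E$ and $f:E\to[0,1]$,
\begin{align}
Q_tf(y+z)&\ge(1-\eps)Q_tf(y)-\e^{-ct},\label{eq:space}\\
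|Q_{t+s}f(y)-Q_tf(y)|&\le\eps\,Q_tf(y)+\e^{-ct}.\label{eq:time}
\end{align}
\end{Lem}

\begin{proof}
For \eqref{eq:space} we may assume $z\ne0$. Let $w_1,\dots,w_m$ be the jumps of a path of $Y$ from $z$ to $0$ in $E$. Divide $[0,t]$ into $m$ equal intervals, and let $N_j$ be the number of jumps equal to $w_j$ in the $j$-th interval. The $N_j$ are independent Poisson variables with means $\gamma_j=q_v(w_j)t/m$.

Take a trajectory started at $y$. For each $j$, add one jump $w_j$ at a uniform time in the $j$-th interval, and move the starting point to $y+z$. At every time, the new trajectory exceeds the old one by some $z+w_1+\dots+w_i\in E$, and the two agree at time $t$. So the new trajectory stays in $E$ if the old one does. Its law has density $\prod_jN_j/\gamma_j$ with respect to $\bQ_{y+z}$. Therefore
\begin{align}
Q_tf(y+z)\ge\bQ_y\Bigl[\prod_{j=1}^m\frac{\gamma_j}{N_j+1}\,f(Y_t);\ T>t\Bigr].
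\end{align}
The product is at least $1-\eps$ outside an event of probability $\e^{-ct}$. This proves \eqref{eq:space}.

Next let $N$ be the total number of jumps up to time $t$. Conditioning on the number of jumps gives
\begin{align}
Q_{t+s}f(y)=\bQ_y[Wf(Y_t);\,T>t],\qquad W=\e^{-as}(1+s/t)^{N}.
\end{align}
We have $\bQ[W^2]=\e^{as^2/t}$, and the probability of $|W-1|>\eps$ is exponentially small in $t$. Now \eqref{eq:time} follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{A Liouville theorem}\label{sec:liouville}

In this section we fix $v\in C$. We call $h:E\to[0,\infty)$ {\it harmonic} if $Q_th=h$ for all $t$, and {\it increasing} if $h(y+z)\ge h(y)$ for all $y,z\in E$.

\begin{Thm}\label{thm:liouville}
A harmonic function is increasing if and only if it grows at most polynomially. There is at most one such function with $h(0)=1$.
\end{Thm}

We compare $h(y)$ with the values of $h$ near the points
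\begin{align}
\xi_n:=4^nv+2^nb\qquad(n\ge0),
\end{align}
which follow the drift at diffusive distance from the boundary. Note that $\xi_{n+1}\succeq\xi_n\succeq2^nb$.

\begin{Lem}\label{lem:deep}
For $\delta,r>0$ there are $c>0$ and $n_0$ with the following property. If $n\ge n_0$ and $0\le s\le4^n/2$, and if $y\in E$ satisfies
\begin{align}
y\succeq\delta2^nb\quad\text{and}\quad y\succeq sv-r2^nb,\label{eq:deep}
\end{align}
then $\bQ_y[T>4^n-s,\ Y_{4^n-s}\succeq\xi_n]\ge c$.
\end{Lem}

\begin{proof}
Put $\psi(u)=\min(2u,1)(r+1+\delta)b$ for $u\in[0,1]$. The covariance of $Z_1$ is non-degenerate. By Donsker's theorem, for large $n$ the event
\begin{align}
\sup_{0\le u\le1}|2^{-n}Z_{4^nu}-\psi(u)|<\delta
\end{align}
has probability at least some $c>0$. On this event $Z_{4^nu}\succeq2^n(\psi(u)-\delta b)$. Since $v\in C$, the first condition in \eqref{eq:deep} gives $Y_{4^nu}\succeq0$ for all $u\le1$. The second gives
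\begin{align}
Y_{4^n-s}\succeq sv-r2^nb+(4^n-s)v+(r+1)2^nb=\xi_n.
\end{align}
\end{proof}

Take $\delta=1/4$, $r=1$ and $s=4^{n-1}$ in the lemma, and write the resulting constant as $2^{-\beta}$ with $\beta>0$. With these parameters, the lemma applies to every $y\succeq4^{n-1}v+2^{n-2}b$. Define
\begin{align}
u_n(y):=\bQ_y[T>4^n,\ Y_{4^n}\succeq\xi_n].
\end{align}
This is positive by (A2). The Markov property gives
\begin{align}
u_n(y)\ge2^{-\beta}u_{n-1}(y)\qquad(n\ge n_0,\ y\in E).\label{eq:u}
\end{align}

Let $h$ be increasing and harmonic, and put
\begin{align}
H_n:=\sup\{h(w)\mid w\in E,\ w\preceq\xi_n\}.
\end{align}
Then $H_n\le h(w')$ for every $w'\in E$ with $w'\succeq\xi_n$. After enlarging $n_0$, we find for each $n\ge n_0$ a lattice point $y$ with $4^{n-1}v+2^{n-2}b\preceq y\preceq\xi_{n-1}$. Lemma \ref{lem:deep} then gives $H_{n-1}\ge h(y)\ge2^{-\beta}H_n$. If $|w-4^nv|\le2^{n+j}$ with $j\ge0$, then $w\preceq\xi_{n+j}$, so $h(w)\le2^{\beta j}H_n$. Hence
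\begin{align}
h(w)\le2^\beta\bigl(1+2^{-n}|w-4^nv|\bigr)^\beta H_n\qquad(w\in E,\ n\ge n_0).\label{eq:growth}
\end{align}

The following estimate is the heart of the proof.

\begin{Prop}\label{prop:bhp}
There is a constant $K_0$, and for each $y\in E$ an integer $n(y)$, such that every increasing harmonic function satisfies
\begin{align}
H_nu_n(y)\le h(y)\le K_0H_nu_n(y)\qquad(n\ge n(y)).
\end{align}
\end{Prop}

\begin{proof}
The lower bound follows from $h(y)=Q_{4^n}h(y)$. We prove the upper bound with constants that depend on neither $y$ nor $h$. Put $\alpha=\beta+1$ and $k=2\alpha+2$. Let $S_{-1}=1$ and $S_j=\bQ_y[T>4^j]$ for $j\ge0$, and set
\begin{align}
m_n:=\max_{-1\le j\le n}2^{\alpha(j-n)}S_j,\qquad Z_n^*:=\sup_{s\le4^n}|Z_s|.
\end{align}

{\it Step 1.} We claim that
\begin{align}
\bQ_y[T>4^n,\ Z^*_n>r2^n]\le Kr^{-k}m_n\qquad(r\ge1).\label{eq:tailZ}
\end{align}
Let $I_0=[0,1]$ and $I_j=[4^{j-1},4^j]$ for $j\ge1$. Let $M_j$ be the maximal displacement of $Z$ during $I_j$, measured from its position at the start of $I_j$. Doob's inequality and (A1) give $\bQ[M_j^k]\le K2^{jk}$. If $Z_n^*>r2^n$, then $M_j>r2^{(n+j)/2}/4$ for some $0\le j\le n$. The variable $M_j$ is independent of survival up to the start of $I_j$, and $S_{j-1}\le2^{\alpha(n-j+1)}m_n$. So the left side of \eqref{eq:tailZ} is at most
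\begin{align}
\sum_{j=0}^nS_{j-1}\,Kr^{-k}2^{-k(n-j)/2}\le K'r^{-k}m_n\sum_{j=0}^n2^{-(n-j)}.
\end{align}

{\it Step 2.} Call $n$ a {\it record} if $m_n=S_n$. We claim that there are $c_1>0$ and $n_1\ge n_0$ such that
\begin{align}
u_n(y)\ge c_1S_n\qquad\text{for every record }n\ge n_1.\label{eq:record}
\end{align}
Choose $r$ so that the right side of \eqref{eq:tailZ} is at most $m_n/4$. By the central limit theorem there is $p>0$ with $\bQ[Z_l\succeq\sqrt l\,b]\ge p$ for all large $l$. Choose an integer $L$ with $2^\alpha(1-p)^{L^2}\le1/4$. Divide $[4^{n-1},4^n/2]$ into $L^2$ intervals of length $l=4^{n-1}/L^2$, and call an interval {\it good} if the increment of $Z$ over it is $\succeq\sqrt l\,b$.

Let $n$ be a large record. Then $S_{n-1}\le2^\alpha S_n$. The probability that $T>4^{n-1}$ and no interval is good is therefore at most $(1-p)^{L^2}S_{n-1}\le S_n/4$. Hence, with probability at least $S_n/2$, we have $T>4^n$ and $Z_n^*\le r2^n$, and some interval is good. At the right endpoint $s$ of a good interval we then have
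\begin{align}
Y_s\succeq Y_{s-l}+lv+\sqrt l\,b\succeq\frac{2^n}{2L}\,b,\qquad Y_s=y+sv+Z_s\succeq sv-r2^nb.
\end{align}
Thus $Y_s$ satisfies \eqref{eq:deep} with $\delta=1/(2L)$. Stop at the first endpoint $s<T$ at which $Y_s$ satisfies \eqref{eq:deep}. The strong Markov property and Lemma \ref{lem:deep} give \eqref{eq:record}.

{\it Step 3.} We pass from records to all large $n$. By \eqref{eq:u} and $\alpha>\beta$, we have $2^{\alpha n}S_n\ge2^{\alpha n}u_n(y)\to\infty$. Let $n'\le n$ be an index at which the maximum defining $m_n$ is attained. Then $n'$ is a record, and $n'\to\infty$ as $n\to\infty$. For $n$ large, depending on $y$, we obtain from \eqref{eq:u} and \eqref{eq:record}
\begin{align}
u_n(y)\ge2^{-\beta(n-n')}u_{n'}(y)\ge c_12^{-\alpha(n-n')}S_{n'}=c_1m_n.\label{eq:all}
\end{align}

{\it Step 4.} Take $n$ so large that \eqref{eq:all} holds and $|y|\le2^n$. By \eqref{eq:growth} and \eqref{eq:tailZ}, together with $S_n\le m_n$ and $k>\beta$,
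\begin{align}
h(y)\le2^\beta H_n\,\bQ_y\bigl[(2+2^{-n}Z_n^*)^\beta;\ T>4^n\bigr]\le KH_nm_n\le\frac K{c_1}H_nu_n(y).
\end{align}
\end{proof}

We can now prove the Liouville theorem.

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
An increasing harmonic function has polynomial growth by \eqref{eq:growth}. Conversely, let $h$ be harmonic with polynomial growth. Apply \eqref{eq:space} to $f=(h\wedge A)/A$, where $A=\e^{ct/2}$. Since $h\wedge A\ge h-h^2/A$, we get
\begin{align}
h(y+z)\ge(1-\eps)\bigl(h(y)-A^{-1}Q_t(h^2)(y)\bigr)-A^{-1}.
\end{align}
The quantity $Q_t(h^2)(y)$ grows polynomially in $t$. Letting $t\to\infty$ and then $\eps\to0$, we see that $h$ is increasing.

Let $h$ and $h'$ be increasing and harmonic with $h(0)=h'(0)=1$. Proposition \ref{prop:bhp}, used at $y$ and at $0$ with the same large $n$, gives
\begin{align}
h(y)\ge\frac{u_n(y)}{K_0u_n(0)}\ge K_0^{-2}h'(y)\qquad(y\in E).\label{eq:compar}
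\end{align}
Put $\gamma=\inf_Eh/h'\le1$ and suppose that $\gamma<1$. The function $(h-\gamma h')/(1-\gamma)$ is non-negative and harmonic, equals $1$ at $0$, and has polynomial growth. It is therefore increasing, and by \eqref{eq:compar} it is at least $K_0^{-2}h'$. This contradicts the definition of $\gamma$. Hence $h\ge h'$, and by symmetry $h=h'$.
\end{proof}

\section{Ratio limits and the Martin boundary}\label{sec:ratio}

The Liouville theorem yields a ratio limit for all functionals that do not decay exponentially.

\begin{Prop}\label{prop:ratio}
Let $v\in C$. The limit $h_v$ in \eqref{eq:hv} exists and is the increasing harmonic function with $h_v(0)=1$. More generally, suppose that $t_n\to\infty$, $f_n:E\to[0,1]$ and $t_n^{-1}\log Q_{t_n}f_n(0)\to0$. Then
\begin{align}
F_n(y):=\frac{Q_{t_n}f_n(y)}{Q_{t_n}f_n(0)}\xrightarrow[n\to\infty]{}h_v(y)\qquad(y\in E).
\end{align}
Moreover, for each $\eta>0$ there is $K$ such that, for all large $n$,
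\begin{align}
F_n(y)\le K\e^{\eta|y|}\qquad(y\in E).\label{eq:dom}
\end{align}
\end{Prop}

\begin{proof}
We first prove \eqref{eq:dom}. Fix $j$ with $2^j\ge4R_0$ and put $s=4^j$. By \eqref{eq:u}, there is a finite set $A\subset E$ of points $w\succeq2^jb$ such that
\begin{align}
\gamma:=\sum_{w\in A}p^v_s(0,w)\ge u_j(0)/2\ge c_02^{-\beta j},
\end{align}
with $c_0$ independent of $j$. Let $y,y'\in E$ satisfy $|y-y'|\le2^j$. For $w\in A$, the point $z=w+y-y'$ lies in a finite subset of $E$ that does not depend on $y$ and $y'$. Also $p^v_s(y,y+w)\ge p^v_s(0,w)$. By Lemma \ref{lem:comp} with $\eps=1/2$, for large $t$ and all $f:E\to[0,1]$,
\begin{align}
2Q_tf(y)+\e^{-ct}\ge Q_{t+s}f(y)&\ge\sum_{w\in A}p^v_s(0,w)Q_tf(y+w)\notag\\
&\ge\gamma\bigl(\tfrac12Q_tf(y')-\e^{-ct}\bigr).
\end{align}
So $\Phi=Q_tf+\e^{-ct}$ satisfies $\Phi(y')\le(5/\gamma)\Phi(y)$. Following the segment $[0,y]$, we can go from $0$ to any $y\in E$ in at most $1+2^{1-j}|y|$ steps in $E$, each of length at most $2^j$. Hence
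\begin{align}
\Phi(y)\le(5/\gamma)^{1+2^{1-j}|y|}\,\Phi(0).
\end{align}
Choose $j$ so large that $2^{1-j}\log(5/\gamma)\le\eta$. Since $\e^{-ct_n}=o(Q_{t_n}f_n(0))$, we obtain \eqref{eq:dom}.

By \eqref{eq:dom}, every subsequence of $(F_n)$ has a further subsequence converging pointwise to some $h$ with $h(0)=1$. The function $h$ is increasing by \eqref{eq:space}. By \eqref{eq:time} we have $Q_sF_n(y)-F_n(y)\to0$, so \eqref{eq:dom} and dominated convergence give $Q_sh=h$. By Theorem \ref{thm:liouville}, all these limits coincide. Finally, the choice $f_n=1$ is admissible, because $\bQ_0[T>t]$ decays at most polynomially by \eqref{eq:u}. This identifies the limit with \eqref{eq:hv}.
\end{proof}

For $v$ in the interior of $C$, the definition gives $h_v(y)=\bQ_y[T=\infty]/\bQ_0[T=\infty]$. We proceed to the Martin boundary.

\begin{proof}[Proof of Theorem \ref{thm:martin}]
(i) By Lemma \ref{lem:lower} (ii), Proposition \ref{prop:ratio} applies to $f_n=1_{\{x_n\}}$. By \eqref{eq:rev},
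\begin{align}
\frac{p_{t_n}(x_n,y)}{p_{t_n}(x_n,0)}=\e^{-\theta(v)\cdot y}F_n(y)\to g_v(y).\label{eq:kernel}
\end{align}
If $v_n\to v$ in $C$, choose $t_n\ge n$ and $x_n\in E$ such that $|x_n/t_n-v_n|\le1/n$ and the ratio in \eqref{eq:kernel} is within $1/n$ of $g_{v_n}(y)$. This shows $g_{v_n}(y)\to g_v(y)$. A subsequence argument now gives, for each $M$,
\begin{align}
\sup_{x\in E,\ |x|\le Mt}\Bigl|\frac{p_t(x,y)}{p_t(x,0)}-g_{x/t}(y)\Bigr|\xrightarrow[t\to\infty]{}0.\label{eq:unif}
\end{align}

(ii) By \eqref{eq:rev} and the harmonicity of $h_v$,
\begin{align}
\sum_xg_v(x)p_t(x,y)=\e^{-\lambda(v)t}g_v(y).\label{eq:inv}
\end{align}
As $C_\lambda$ is compact, this proves the ``if'' part.

Conversely, let $g$ satisfy the equation. Using it at time $|x|$ and at the point $0$, together with \eqref{eq:rev} and Lemma \ref{lem:lower} (i), we get $g(x)\le g(0)\e^{K|x|}$. By \eqref{eq:mgf} there is $M$ such that $\e^{\lambda t}\sum_{|x|>Mt}g(x)p_t(x,y)\to0$ for every $y$. Thus the measures
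\begin{align}
\varpi_t:=\e^{\lambda t}\sum_xg(x)p_t(x,0)\,\delta_{x/t},
\end{align}
each of mass $g(0)$, are tight. By \eqref{eq:unif}, any weak limit point $\varpi$ satisfies $g=\int g_v\,\varpi(dv)$. Then \eqref{eq:inv} at $y=0$ gives $\int\e^{-\lambda(v)t}\varpi(dv)=g(0)\e^{-\lambda t}$ for all $t\ge0$. So $\varpi$ is carried by $C_\lambda$.

For uniqueness, suppose that $g=\int g_v\,\varpi(dv)$ with $\varpi$ carried by $C_\lambda$. By \eqref{eq:rev},
\begin{align}
\varpi_t=\int\varpi(dv)\sum_xp^v_t(0,x)h_v(x)\,\delta_{x/t}.
\end{align}
The inner sum is a probability measure. It converges to $\delta_v$ by \eqref{eq:chernoff} and the polynomial growth of $h_v$. Hence $\varpi_t\to\varpi$, and $g$ determines $\varpi$.

(iii) By \eqref{eq:rev}, $G_\lambda(x,y)=\e^{\theta(v)\cdot(x-y)}\int_0^\infty p^v_t(y,x)dt$. Lemma \ref{lem:lower} (ii), applied to times within distance $1$ of $|x_n|/|v|$, gives $\int_0^\infty p_t^v(0,x_n)dt\ge\e^{-o(|x_n|)}$. If $|x_n/t-v|>\eps$, then $|x_n-tv|\ge c(t+|x_n|)$. By \eqref{eq:chernoff}, these times contribute $O(\e^{-c|x_n|})$ to the integrals for $y$ and for $0$, which is negligible. For the remaining times we use \eqref{eq:unif}. Letting $\eps\to0$ and using the continuity of $g_v(y)$ in $v$, we obtain the claim.
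\end{proof}

\section{Convergence to quasi-stationary distributions}\label{sec:qsd}

We now prove the two main results.

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) A quasi-stationary distribution with rate $\lambda$ is a function $g$ as in Theorem \ref{thm:martin} (ii) with total mass $1$. Since $\sum_yg_v(y)=\infty$ for $v\notin\cV$, the measure $\varpi$ is carried by $\cV_\lambda$. Put $\pi(dv)=\sum_yg_v(y)\,\varpi(dv)$. This is a bijection between such measures $\varpi$ and $\cP(\cV_\lambda)$, so (i) follows.

(iii) Let $\widehat C=C\cup\{\infty\}$ be the one-point compactification, and put $\nu_\infty=0$. We claim that, if $t_n\to\infty$ and $x_n/t_n\to v\in\widehat C$, then
\begin{align}
\bP_{x_n}[X_{t_n}=y\mid T>t_n]\to\nu_v(y).\label{eq:cond}
\end{align}
For $v\in C$, the left side equals $r_n(y)/\sum_zr_n(z)$, where $r_n(z)=p_{t_n}(x_n,z)/p_{t_n}(x_n,0)\to g_v(z)$. If $v\in\cV$, then $\theta(v)\cdot z\ge2\eta|z|$ on $C$ for some $\eta>0$. By \eqref{eq:kernel} and \eqref{eq:dom} we have $r_n(z)\le K\e^{-\eta|z|}$, and dominated convergence applies. If $v\in C\setminus\cV$, then $\sum_zr_n(z)\to\infty$ by Fatou's lemma. For $v=\infty$, we use the bound $p_t(x,y)\le K\e^{Kt-|x-y|}$ from \eqref{eq:mgf}, together with $\bP_x[T>t]\ge\exp(-t\sum_wq(w))$. This proves \eqref{eq:cond}.

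As in the proof of \eqref{eq:unif}, it follows that $v\mapsto\nu_v(y)$ is continuous on $\widehat C$ and that
\begin{align}
\sup_{x\in E}\bigl|\bP_x[X_t=y\mid T>t]-\nu_{x/t}(y)\bigr|\xrightarrow[t\to\infty]{}0.
\end{align}
Averaging over $x$ with the weights $\bP_\mu[X_0=x\mid T>t]$ gives (iii).

(ii) If $\pi_t\to\pi$, then $\mu_t\to\nu_\pi$ by (iii) and the continuity of $\nu_v(y)$. Conversely, suppose that $\mu_t\to\nu_\pi$, and let $\pi'\in\cP(\widehat C)$ be any limit point of $\pi_t$. By (iii), $\nu_\pi=\int\nu_v\,\pi'(dv)$. Comparing total masses gives $\pi'(\cV)=1$. By \eqref{eq:inv}, we have $\int\e^{-\lambda(v)t}\pi'(dv)=\e^{-\lambda t}$ for all $t$, so $\pi'(\cV_\lambda)=1$. Now (i) gives $\pi'=\pi$. Hence $\pi_t\to\pi$.
\end{proof}

For Theorem \ref{thm:tail} we use two estimates on the exponential scale. Put
\begin{align}
I(v):=\lambda(v)-\theta(v)\cdot v=\max_{\phi\in\bR^d}\{-\phi\cdot v-\kappa(\phi)\}.
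\end{align}
By \eqref{eq:rev} and Lemma \ref{lem:lower} (ii),
\begin{align}
t^{-1}\log p_t(x,y)\to-I(v)\qquad(t\to\infty,\ (x-y)/t\to v).\label{eq:ld}
\end{align}
Since $\phi\cdot X_t\ge0$ on $\{T>t\}$ for $\phi\in C^*$, we also have
\begin{align}
\bP_x[T>t]\le\e^{\phi\cdot x+t\kappa(\phi)}\qquad(\phi\in C^*).\label{eq:upper}
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
Write $\theta=\theta(v)$ and $S(t)=\bP_\mu[T>t]$. By \eqref{eq:ld} with $y=0$ and \eqref{eq:upper} with $\phi=\theta$,
\begin{align}
t^{-1}\log\bP_x[T>t]\to\theta\cdot v-\lambda\qquad(t\to\infty,\ x/t\to v).\label{eq:surv}
\end{align}
Convexity gives $\kappa(\phi)\ge-\lambda-v\cdot(\phi-\theta)$, and therefore $\ell_\lambda(v)=\theta\cdot v$. If $v=0$, then $\theta$ is the only point with $\kappa\le-\lambda$, and $\ell_\lambda(x)=\theta\cdot x$ for all $x$.

(i) Suppose that $\mu_t\to\nu_v$. Then $S(t+1)/S(t)\to\e^{-\lambda}$, so $t^{-1}\log S(t)\to-\lambda$. By Theorem \ref{thm:main}, $\pi_t\to\delta_v$. A ball of radius $t$ contains $O(t^d)$ lattice points, so there are $x_t\in E$ with $x_t/t\to v$ and
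\begin{align}
ct^{-d}S(t)\le\mu(x_t)\bP_{x_t}[T>t]\le S(t)
\end{align}
for large $t$. Together with \eqref{eq:surv}, this gives (T2).

To prove (T1), let $|x_n|\to\infty$ and $x_n/|x_n|\to u$. Fix $r>0$ and $u'\in C$. Put $t_n=r|x_n|$ and take $y_n\in E$ within distance $R_0$ of $|x_n|u'$. From $\mu(x_n)p_{t_n}(x_n,y_n)\le S(t_n)$ and \eqref{eq:ld}, we get
\begin{align}
\tau_\mu(u)\ge r\lambda-rI\Bigl(\frac{u-u'}r\Bigr)=\min_{\phi\in\bR^d}\bigl\{\phi\cdot(u-u')+r(\kappa(\phi)+\lambda)\bigr\}.
\end{align}
The expression in braces is affine in $(r,u')$, and it is convex and coercive in $\phi$. By the minimax theorem \cite[Theorem 37.3]{Rock}, the supremum over $r>0$ and $u'\in C$ may be exchanged with the minimum. For fixed $\phi$, this supremum equals $\phi\cdot u$ if $\phi\in C^*$ and $\kappa(\phi)\le-\lambda$, and it equals $\infty$ otherwise. Hence $\tau_\mu(u)\ge\ell_\lambda(u)$.

(ii), (iii) The necessity in (iii) is contained in (i). For $v=0$, condition (T2) holds with $x_t$ a fixed point of the support of $\mu$. We prove both sufficiency statements by showing that $\pi_t\to\delta_v$.

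By (T2) and \eqref{eq:surv}, $\liminf t^{-1}\log S(t)\ge-\lambda$. The hypotheses imply $\tau_\mu(u)>0$ for every unit vector $u\in C$. By compactness, $\mu(x)\le\e^{-c|x|}$ for large $|x|$. Hence there is $M$ with $\mu\{|x|>Mt\}\le\e^{-(\lambda+1)t}$ for large $t$. Only $O(t^d)$ starting points remain. It is therefore enough to show that, if $t_n\to\infty$ and $x_n/t_n\to v'\ne v$, then
\begin{align}
J:=\limsup_{n\to\infty}t_n^{-1}\log\bigl(\mu(x_n)\bP_{x_n}[T>t_n]\bigr)<-\lambda.
\end{align}

Suppose first that $v\ne0$ and $v'\notin[0,\infty)v$. Use \eqref{eq:upper} with a minimizer $\phi$ in the definition of $\ell_\lambda(v')$. The strict inequality in (T1) gives
\begin{align}
J\le-|v'|\tau_\mu(v'/|v'|)+\ell_\lambda(v')-\lambda<-\lambda.
\end{align}
In the remaining cases $\ell_\lambda(v')=\theta\cdot v'$, so $\limsup t_n^{-1}\log\mu(x_n)\le-\theta\cdot v'$. For small $\eps>0$, the point $\phi=\theta+\eps(v-v')$ lies in $C^*$. Then \eqref{eq:upper} gives
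\begin{align}
J\le\eps(v-v')\cdot v'+\kappa(\phi)=-\lambda-\eps|v-v'|^2+O(\eps^2)<-\lambda.
\end{align}

Finally, suppose that $\log\mu(x)=-\theta\cdot x+o(|x|)$. Then (T2) holds and $\tau_\mu(u)=\theta\cdot u\ge\ell_\lambda(u)$. For $v=0$ we apply (iii). For $v\ne0$, recall that $\theta\in\operatorname{int}C^*$. By the Lagrange multiplier rule, $\theta$ is a minimizer in the definition of $\ell_\lambda(u)$ only if $u$ is a positive multiple of $-\nabla\kappa(\theta)=v$. So (ii) applies.
\end{proof}

\begin{Rem}\label{rem:strict}
Let $d\ge2$ and $\lambda<\lambda_0$, and suppose that $\cV_\lambda\ne\emptyset$. The set $\cV_\lambda$ is relatively open in $C_\lambda$, so it is infinite. For distinct $v,v'\in\cV_\lambda$, the law $\mu=(\nu_v+\nu_{v'})/2$ satisfies (T1) and (T2) for $v$. It is itself quasi-stationary, so it is not attracted to $\nu_v$.
\end{Rem}

\begin{Rem}\label{rem:example}
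Let $C=[0,\infty)^2$ and
\begin{align*}
q(1,0)=q(1,1)=\tfrac12,\qquad q(-1,0)=q(-1,-1)=2,\qquad q(0,\pm1)=1,
\end{align*}
with no other jumps. The minimizer of $\kappa$ is $(\log2,0)$, which lies on the boundary of $C^*=C$. Hence $\mu_t(y)\to0$ for every finitely supported $\mu$ and every $y$. On the other hand, $-\nabla\kappa(0)=(3,3/2)$ lies in the interior of $C$, so $-\nabla\kappa(\theta)\in\cV$ for all small $\theta\in(0,\infty)^2$. Thus this walk has no Yaglom limit, but it has a two-parameter family of extreme quasi-stationary distributions. By Theorem \ref{thm:tail}, each of them attracts the corresponding product of geometric laws.
\end{Rem}

\end{document}
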